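\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GM}{\mathbb{G}_{\mathrm m}}
\newcommand{\kb}{\bar k}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}

\title{Maximal algebraic subgroups of maximal rank of the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximal algebraic subgroups of the group of birational transformations of an $n$-dimensional variety that contain a torus of dimension $n$. The dimension and the base field are arbitrary, the subgroups may be disconnected and the torus may be non-split. In the split connected case, conjugacy classes correspond to finitely generated monoids with a multiset of generators in which every irreducible element is repeated. We also show that every connected algebraic subgroup of maximal rank of the Cremona groups over a field lies in a maximal connected one if and only if the field is separably closed.
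\end{abstract}

\maketitle

\section*{Introduction}

Fix a field $k$, with separable and algebraic closures $k_s\subset\kb$, and a geometrically integral $k$-variety $X$ of dimension $n\geq 1$. An \emph{algebraic subgroup} of $\Bir(X)$ is a smooth algebraic $k$-group $G$ acting, with trivial scheme-theoretic kernel, on a birational model of $X$. We identify it with the subgroup $G(\kb)$ of $\Bir(X_{\kb})$. It has \emph{maximal rank} if it contains a torus of dimension $n$. It is \emph{maximal} (resp.~\emph{maximal connected}) if it is maximal for inclusion among all (resp.~all connected) algebraic subgroups.

The basic examples come from toric geometry. Let $N$ and $M$ be dual lattices of rank $n$. Following \cite{AS}, a finite set $S\subset N$ is \emph{complete} if it spans $N_\RR$ as a cone. It is \emph{suitable} if for each $\rho\in S$ some $e\in M$ takes the value $-1$ on $\rho$ and is non-negative on $S\setminus\{\rho\}$. When both properties hold, the cones over the faces of the convex hull of $S$ define a toric Fano variety $X_S$, in general singular, whose rays are the elements of $S$. A \emph{form} of $X_S$ is a variety $Y$ that becomes isomorphic to $X_S$ over $k_s$. We write $\Aut(Y)$ for its reduced automorphism group-scheme and $\Aut^0(Y)$ for the neutral component. Our first result treats the split connected case.

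\begin{theorem}\label{thm split}
Every connected algebraic subgroup of $\Bir(\PP^n_k)$ containing a split torus of dimension $n$ is conjugate to a subgroup of $\Aut^0(X_S)$ for some complete suitable set $S$, and all the groups $\Aut^0(X_S)$ are maximal connected. Their conjugacy classes are in bijection with the isomorphism classes of pairs $(P,\mathcal A)$, where
\begin{itemize}
\item $P$ is a finitely generated cancellative commutative monoid without non-zero units;
\item $\mathcal A$ is a multiset of $n+\operatorname{rank}(P)$ non-zero elements of $P$ in which every irreducible element of $P$ occurs at least twice.
\end{itemize}
\end{theorem}

Further families appear when the group is disconnected or the torus is not split. To describe them, let $G$ be an algebraic subgroup of $\Bir(X)$ containing an $n$-dimensional torus $T$, with geometric character and cocharacter lattices $M$ and $N$. Let $\Gamma\subset\GL(N)$ be the image of the Galois group, let $W=(N_G(T)/T)(\kb)\subset\GL(N)$, and let $\Pi$ be the finite group $W\Gamma$. Each root of $G$ comes with a vector of $N$, its \emph{ray}. We denote by $R$ the set of roots and by $S$ the set of their rays. The set $S$ has a natural partition into \emph{blocks}, which for reductive $G^0$ correspond to the simple factors (see Section \ref{sec prelim} for the definitions).

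\begin{theorem}\label{thm main}
Let $G$ be an algebraic subgroup of maximal rank of $\Bir(X)$.
\begin{enumerate}[$(i)$]
\item If $Y$ is a form of some $X_{S'}$, then $\Aut(Y)$ is maximal and $\Aut^0(Y)$ is maximal connected in $\Bir(Y)$. A birational map between two such varieties that conjugates their groups $\Aut^0$ is an isomorphism.
\item If $G$ is maximal (resp.~maximal connected) and $G^0$ is not reductive, then $G=\Aut(Y)$ (resp.~$G=\Aut^0(Y)$) for a birational model $Y$ of $X$ as in $(i)$.
\item Assume that $G^0$ is reductive. Then $G$ lies in an algebraic subgroup of larger dimension if and only if one of the following holds.
\begin{enumerate}
\item[\rm(E1)] There are a $\Pi$-fixed $v\in N$ and an $m\in M$, non-negative on $S$, with $\pr vm=-1$.
\item[\rm(E2)] There are $\rho\in S$ and $m\in M$ with $\pr\rho m=-1$, such that $m$ vanishes on $\Pi\rho\setminus\{\rho\}$ and is non-negative on $S\setminus\Pi\rho$.
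\item[\rm(E3)] There is a $\Pi$-orbit $O\subset N$ with a $\Pi$-invariant partition such that the lattice of integer vectors supported on $O$ with zero sum on each part lifts $\Pi$-equivariantly along the evaluation map $M\to\ZZ^{S\cup O}$. Here either $O\cap S=\emptyset$ and the parts are not singletons, or $O\subset S$ and the partition is strictly coarser than the partition into blocks.
\end{enumerate}
Thus a connected $G$ is maximal connected if and only if these three conditions fail. An arbitrary $G$ is maximal if and only if they fail and $W$ is maximal among the finite subgroups of $\GL(N)$ that preserve $R$ and are normalized by $\Gamma$.
\end{enumerate}
\end{theorem}

Corollary \ref{cor tori} spells this out when $G^0$ is a torus, and Remark \ref{rem low} lists the groups in dimensions $2$ and $3$ over an algebraically closed field. Theorem \ref{thm main} also shows that the splitting hypothesis in Theorem \ref{thm split} cannot be dropped over any field where it is a restriction.

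\begin{theorem}\label{thm fields}
If $k$ has a separable extension of degree $d\geq2$, then for every $n\geq 2d+1$ the group $\Bir(\PP^n_k)$ has a connected algebraic subgroup of maximal rank that lies in no maximal connected algebraic subgroup. Consequently, every connected algebraic subgroup of maximal rank of every $\Bir(\PP^n_k)$ lies in a maximal connected one if and only if $k$ is separably closed.
\end{theorem}

The study of these groups goes back to Demazure \cite{De}, who introduced toric varieties for this purpose. He described the connected subgroups containing a split $n$-dimensional torus by their roots, realized them on smooth toric varieties, and classified the semisimple ones. His description of the automorphism group was extended to singular complete toric varieties by Cox \cite{Cox} and by Liendo and Lucchini Arteche \cite{LL}, among others. Section \ref{sec prelim} recasts this material in the form we need; see also \cite{Nill} for the block structure. The new part is the analysis, in Sections \ref{sec main} and \ref{sec cont}, of when such a group can be enlarged. Suitable sets and their Gale duals were studied in \cite{Ar,AS} in connection with homogeneity properties of toric varieties, and \cite{AS} lists the complete ones for $n\leq3$.

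In low dimension, much more is known than the case of maximal rank. Blanc \cite{Bl} classified the maximal algebraic subgroups of the complex plane Cremona group, and the infinite ones are classified over perfect fields in \cite{SZ}. The maximal connected subgroups for $n=3$, over an algebraically closed field of characteristic $0$, are due to Umemura \cite{Um} and to Blanc, Fanelli and Terpereau \cite{BFT}. Finite extensions of tori acting on toric Fano varieties are studied in \cite{CDK}. Connected subgroups lying in no maximal one were constructed in \cite{FZ,FFZ,Ko} from very unstable $\PP^1$-bundles, and Proposition \ref{prop unstable} is a toric version of that idea. We make no claim about subgroups of smaller rank or about non-smooth subgroup-schemes.

\section{Preliminaries on subgroups of maximal rank}\label{sec prelim}

We refer to \cite[\S1]{De} for the basic facts on algebraic subgroups of $\Bir(X)$. An inclusion $G(\kb)\subset G'(\kb)$ comes from a closed immersion, whose graph is the subgroup-scheme of $G\times G'$ on which the two actions agree. If $T$ is an $n$-dimensional torus in $\Bir(X)$, then $X$ is birational to a $T$-torsor $E$. We fix such a $T$ and a point of $E(k_s)$, which identifies $\Bir(X_{\kb})$ with $\Bir(T_{\kb})$. In this group $T$ is its own centralizer, and its normalizer is $T\rtimes\GL(N)$. Each element of the Galois group acts on $E_{k_s}$ through its action on coefficients, followed by a monomial map from $\Gamma$ and a translation. In particular, for every $\Gamma$-stable projective fan $\Sigma$, the toric variety $X_\Sigma$ descends to a compactification of $E$.

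A \emph{root} is a pair $\alpha=(e,\rho)\in M\times N$ with $\pr\rho e=-1$, and $\rho$ is its \emph{ray}. We often regard a root as the linear form $e$. It defines the group $U_\alpha$ of birational maps
\begin{equation}\label{eq root}
\chi^m\longmapsto\chi^m(1+s\chi^e)^{\pr\rho m},\qquad m\in M,\quad s\in\kb .
\end{equation}
These groups are normalized by $T$, and they are permuted in the obvious way by $\GL(N)$ and by the Galois group. The root $\alpha$ is a \emph{Demazure root} of a complete fan $\Sigma$ if $\rho$ is a ray of $\Sigma$ and $e$ is non-negative on the other rays. In that case $U_\alpha$ is a closed subgroup of the automorphism group-scheme of $X_\Sigma$, isomorphic to the additive group \cite[Thm.~2$(i)$]{LL}.

\begin{remark}
We do not use the smoothness assertion of \cite[Thm.~2$(ii)$]{LL}, which can fail for singular varieties in positive characteristic. In characteristic $2$, the vector field $w\,\partial/\partial z$ is tangent to the cone $xy=z^2$ in $\PP^3$ and does not vanish at its vertex.
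\end{remark}

Let $R$ be a finite set of roots with set of rays $S$. We call $R$ \emph{triangular} if it can be equipped with a partition of $S$ into \emph{blocks}, a \emph{level} function $\ell\colon S\to\RR$ constant on blocks, and elements $e_{\rho\sigma}\in M$ for $\rho,\sigma$ in a common block, subject to the following conditions.
\begin{enumerate}
\item[(T1)] We have $e_{\rho\sigma}+e_{\sigma\sigma'}=e_{\rho\sigma'}$ within each block, and $\pr\tau{e_{\rho\sigma}}=\delta_{\tau\sigma}-\delta_{\tau\rho}$ for all $\tau\in S$.
\item[(T2)] Each $(e,\rho)\in R$ is either \emph{inner}, meaning that $e=e_{\rho\sigma}$ for some $\sigma$, or \emph{outer}, meaning that $e$ is non-negative on the rays of level less than $\ell(\rho)$ and vanishes on all remaining rays other than $\rho$.
\end{enumerate}
In both cases $e$ is non-negative on $S\setminus\{\rho\}$, so $S$ is suitable. Let $c_j$ be the sum of the rays of level $j$. Every $e_{\rho\sigma}$ vanishes on every $c_j$, while for an outer root $(e,\rho)$ we have
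\begin{equation}\label{eq levels}
\pr{c_j}e=-1\quad\text{if } j=\ell(\rho),\qquad\qquad \pr{c_j}e=0\quad\text{if } j>\ell(\rho).
\end{equation}
Let $Q\subset M$ be the subgroup generated by the $e_{\rho\sigma}$. By (T1), evaluation on $S$ maps $Q$ isomorphically onto the lattice of vectors in $\ZZ^S$ with zero sum on each block. We write $S^\vee\subset M_\RR$ for the cone of forms that are non-negative on $S$. Thus $S$ is complete if and only if $S^\vee=\{0\}$, and we always have $Q_\RR\cap S^\vee=\{0\}$.

\begin{lemma}\label{lem construct}
Let $R$ be a $\Gamma$-stable triangular set and let $W\subset\GL(N)$ be a finite group that preserves $R$ and is normalized by $\Gamma$. Then $T$, $W$ and the $U_\alpha$ with $\alpha\in R$ generate an algebraic subgroup of $\Bir(X)$. It is connected if $W$ is trivial.
\end{lemma}

\begin{proof}
Let $C\subset M_\RR$ be the cone spanned by $R$, and write an element $x\in C\cap S^\vee$ as a non-negative combination of roots. If an outer root occurs, let $j$ be the highest level of such a root. Then $\pr{c_j}x<0$ by \eqref{eq levels}, which is impossible. Hence $x\in Q_\RR$ and $x=0$.

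Dually, $S$ and $C^\vee$ span $N_\RR$ as a cone. Choose a finite $W\Gamma$-stable set $F\subset N$ spanning $C^\vee$, and let $\Sigma$ be the fan over the faces of the convex hull of $S\cup F$. For $(e,\rho)\in R$, the vector $\rho$ is the only point of $S\cup F$ where $e$ is negative. So $\rho$ is a vertex and $(e,\rho)$ is a Demazure root of $\Sigma$.

Over $k_s$, the groups $T$ and $U_\alpha$ therefore generate a smooth connected closed subgroup of the automorphism group-scheme of $X_\Sigma$. It is normalized by $W$. Its product with $W$ is Galois-stable, so it descends to $k$ together with $X_\Sigma$.
\end{proof}

Conversely, for an algebraic subgroup $G\supset T$ we put
\[R(G)=\{\alpha\mid U_\alpha\subset G\},\qquad W(G)=G\cap\GL(N),\]
and we let $S(G)$ be the set of rays of $R(G)$. These are the objects $R$, $W$ and $S$ of Theorem \ref{thm main}.

\begin{proposition}\label{prop structure}
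The set $R=R(G)$ and the group $W=W(G)$ are finite. The group $G^0$ is generated by $T$ and the $U_\alpha$ with $\alpha\in R$. Moreover $\dim G=n+|R|$ and $G=G^0W$. The set $R$ has a triangular structure, preserved by every element of $\GL(N)$ that preserves $R$, with the following properties.
\begin{enumerate}[$(a)$]
\item For $\rho\neq\sigma$ in a common block, $(e_{\rho\sigma},\rho)$ belongs to $R$, and $W$ contains the reflection $s_{\rho\sigma}\colon u\mapsto u+\pr u{e_{\rho\sigma}}(\rho-\sigma)$. It acts on $S$ as the transposition of $\rho$ and $\sigma$.
\item The levels are non-negative integers, and a ray has positive level if and only if it is the ray of an outer root.
\item The group $G^0$ is reductive if and only if all roots are inner.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $\kb$. The largest anti-affine subgroup of $G$ is central in $G^0$ \cite[Thm.~1]{Brion}, so it lies in $T$ and is trivial. Thus $G$ is affine. By Chevalley's theorem, the open orbit of $G$ embeds equivariantly in a projective space. Normalizing its closure, we obtain a complete toric variety $X_\Sigma$ on which $G$ acts faithfully.

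Let $A=\Aut^0(X_\Sigma)$, which is affine for the same reason. Let $\mathcal R$ be the set of Demazure roots of $\Sigma$, and let $D_\rho$ be the divisor attached to a ray $\rho$. The group $A$ fixes divisor classes, so it acts on the product of the linear systems $|D_\rho|$. The space $H^0(\mathcal O(D_\rho))$ has as basis the function $1$ and the $\chi^e$ with $(e,\rho)\in\mathcal R$, so this product has dimension $|\mathcal R|$. An automorphism preserving every $D_\rho$ multiplies each character by a constant, and hence lies in $T$. Therefore $\dim A\leq n+|\mathcal R|$, and it follows that
\[\Lie A=\Lie T\oplus\bigoplus_{\alpha\in\mathcal R}\Lie U_\alpha .\]
The non-zero weights occurring here are primitive and pairwise distinct.

Given a subsemigroup of $M$, a smooth affine group with an action of $T$ has a largest $T$-stable smooth connected subgroup whose weights lie in that semigroup, and its Lie algebra is the sum of the corresponding weight spaces \cite[Prop.~3.3.6]{CGP}. For the positive multiples of the weight of $U_\alpha$, this subgroup of $A$ is $U_\alpha$. Applying the same result to $G^0\subset A$, we see that $G$ contains $U_\alpha$ whenever $\Lie G$ contains $\Lie U_\alpha$. Comparing Lie algebras, $T$ and these $U_\alpha$ generate $G^0$. Now let $\beta$ be any root with $U_\beta\subset G$. By the same result $U_\beta=U_\alpha$ for some $\alpha\in\mathcal R$. Then $\beta=\alpha$, since a root $(e,\rho)$ is determined by the weight of its group and by the lattice $\rho^\perp$ of invariant characters. This proves the claims about $R$ and $G^0$. Those about $W$ follow from the conjugacy of maximal tori and the finiteness of $N_G(T)/T$.

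Draw an arrow $\rho\to\sigma$ between elements of $S=S(G)$ if some $(e,\rho)\in R$ is positive on $\sigma$. Define the blocks as the strongly connected components of this graph. Since $\Sigma$ is complete, its rays satisfy a relation $\sum h_\tau\tau=0$ with all $h_\tau>0$. For $(e,\rho)\in R$ we get
\[h_\rho=\sum_{\tau\neq\rho}h_\tau\pr\tau e .\]
So $h$ does not increase along arrows and is constant on blocks. If $e$ is positive on a ray $\sigma$ in the block of $\rho$, this equation shows that $\pr\tau e=\delta_{\tau\sigma}-\delta_{\tau\rho}$ for all rays $\tau$ of $\Sigma$. Summing along paths, we obtain an element $e_{\rho\sigma}\in M$ with these values for any two rays of a block. It is unique, so (T1) holds.

Call the remaining roots outer. Give level $0$ to the blocks with no outer root. To any other block, give the least positive integer exceeding the levels of all other blocks that it reaches by an arrow. Then (T2) holds, and the structure depends only on $R$.

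For $(a)$ we use Cox coordinates, in which $\chi^m=\prod_\tau x_\tau^{\pr\tau m}$. The map \eqref{eq root} for the root $(e_{\rho\sigma},\rho)$ is induced by $x_\rho\mapsto x_\rho+sx_\sigma$. The elementary matrices indexed by the arrows of a strongly connected graph generate the special linear group. So $G$ contains all the maps $x_\rho\mapsto x_\rho+sx_\sigma$ within a block. It also contains $(x_\rho,x_\sigma)\mapsto(x_\sigma,-x_\rho)$, which is $s_{\rho\sigma}$ up to an element of $T$. In particular $W$ is transitive on each block, which gives $(b)$.

If all roots are inner, then $G^0$ is generated by $T$ and by the commuting images of these special linear groups, so it is reductive. If $G^0$ is reductive and $(e,\rho)\in R$, then $R$ contains a root $(-e,\sigma)$. Thus $\rho\to\sigma\to\rho$ and $e$ is inner.
\end{proof}

We say that $G$ is \emph{extendable} if it lies in an algebraic subgroup of larger dimension. By Lemma \ref{lem construct} and Proposition \ref{prop structure}, this happens if and only if $R(G)$ is strictly contained in a $\Pi$-stable triangular set, where $\Pi=W(G)\Gamma$. A connected $G$ is maximal connected if and only if it is not extendable.

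\section{Proof of Theorem \ref{thm main}}\label{sec main}

\subsection*{Proof of Theorem \ref{thm main} $(i)$}
Let $G\supset T$ be an algebraic subgroup such that $S=S(G)$ is complete. We claim that
\begin{equation}\label{eq claim}
\text{every algebraic subgroup $G'\supset G$ acts regularly on $X_S$ over $\kb$.}
\end{equation}
A root of $G'$ whose ray is not in $S$ would be a non-zero element of $S^\vee$. Hence $S(G')=S$. The roots of $G'$ are then Demazure roots of the fan of $X_S$, and $W(G')$ preserves this fan. Proposition \ref{prop structure} gives the claim.

Now let $Y$ be a form of some $X_{S'}$, and let $T$ be a maximal torus of $G=\Aut^0(Y)$ defined over $k$. Maximal tori are conjugate over $\kb$, so the $T$-variety $Y_{\kb}$ is $X_S$ for a complete suitable set $S\subset N$. By suitability, $S(G)=S$. Both maximality assertions follow from \eqref{eq claim}.

Finally, consider a birational map $Y\dashrightarrow Y'$ conjugating $\Aut^0(Y)$ to $\Aut^0(Y')$. Over $\kb$, we may compose it with an automorphism of $Y'$ so that it conjugates the maximal tori and respects base points. It is then monomial. It matches the roots of the two groups, hence their rays, and hence the fans of $Y$ and $Y'$. So it is an isomorphism.

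\subsection*{Proof of Theorem \ref{thm main} $(ii)$}
The following lemma is the main step. Its second part will be used in Section \ref{sec cont}.

\begin{lemma}\label{lem enlarge}
Let $G\supset T$ be an algebraic subgroup such that $S=S(G)$ is not complete, and let $R=R(G)$.
\begin{enumerate}[$(a)$]
\item If $G^0$ is not reductive, then $G$ is extendable.
\item The set $R$ lies in a triangular set, not necessarily $\Pi$-stable, with strictly more rays.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l\geq0$ be the least integer for which some non-zero $m\in S^\vee\cap M$ vanishes on all rays of level greater than $l$. We use the following consequence of \eqref{eq levels}. Given $v_0\in N$, we can choose integers $t_{l+1},t_{l+2},\ldots$ successively so large that
\begin{equation}\label{eq v}
v=v_0-\sum_{j>l}t_jc_j
\end{equation}
is non-negative on all outer roots of level greater than $l$. The vectors $v$ and $v_0$ agree on $Q$, on the outer roots of level at most $l$, and on every form vanishing on the rays of level greater than $l$.

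\smallskip
\emph{Case $l=0$.} If $G^0$ is not reductive, take an outer root $(e,\rho)$. Its level is positive. So adding to $R$ the $\Pi$-orbit of $(e+qm,\rho)$, for an integer $q>0$, preserves (T2) with the same blocks and levels. For large $q$ this root is not in $R$, which proves $(a)$.

For $(b)$, note that $M/Q$ is torsion-free, because $Q$ maps isomorphically onto a direct summand of $\ZZ^S$. Since $m\notin Q$, we can write $m\equiv qm_1 \pmod Q$ with $q>0$ and $m_1$ primitive in $M/Q$. The sum of the values of $m_1$ on a block is non-negative, and it is zero if the block has positive level. Modify $m_1$ by an element of $Q$ so that it is non-zero on at most one ray of each block. Then $m_1$ lies in $S^\vee$ and vanishes on the rays of positive level.

Choose $v_0\in N$ orthogonal to $Q$ with $\pr{v_0}{m_1}=-1$, and define $v$ by \eqref{eq v}. We have $\pr v{m_1}=-1$, so $v\notin S$. The set $R\cup\{(m_1,v)\}$ is triangular, with $\{v\}$ a new block of level $1/2$.

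\smallskip
\emph{Case $l\geq1$.} No non-zero form vanishes on all of $S$. Let $Z$ be the set of rays $\rho$ of level $l$ for which there is an $m_\rho\in M$, necessarily unique, with $\pr\tau{m_\rho}=\delta_{\tau\rho}$ for all $\tau\in S$. The set $Z$ is $\Pi$-stable. It is a union of blocks, and on these blocks $e_{\rho\sigma}=m_\sigma-m_\rho$.

Let us check that $Z\neq\emptyset$. Choose $m$ as in the definition of $l$ with $\pr{c_l}m$ minimal. It is positive on some ray $\rho$ of level $l$, and $R$ contains an outer root $(e,\rho)$. The form $m+e$ lies in $S^\vee$, vanishes on the rays of level greater than $l$, and has a smaller value on $c_l$. Hence $m+e=0$. Since both $m$ and $e$ are non-negative on $S\setminus\{\rho\}$, we get $m=m_\rho$.

Next, let $(e,\rho)\in R$ be any outer root with $\rho\in Z$. The form $e+m_\rho$ lies in $S^\vee$ and vanishes on the rays of level at least $l$. By the minimality of $l$, we have $e=-m_\rho$.

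Put $v_0=-\sum_{\rho\in Z}\rho$ and define $v$ by \eqref{eq v}. This vector is fixed by $\Pi$. It satisfies $\pr v{m_\rho}=-1$ for all $\rho\in Z$, so $v\notin S$. Consider the $\Pi$-stable set
\[R'=R\cup\{(m_\rho,v)\mid\rho\in Z\}.\]
Make $Z\cup\{v\}$ a single block of level $l$. On it, put $e_{\rho\sigma}=m_\sigma-m_\rho$ with the convention $m_v=0$. Keep the other blocks unchanged. Since $v$ is orthogonal to $Q$, condition (T1) holds.

All roots of $R'$ with ray in the new block are inner, by the preceding paragraphs. The other outer roots of $R$ vanish on $v$ if their level is at most $l$, and are non-negative on $v$ otherwise. So $R'$ is triangular, which proves both $(a)$ and $(b)$.
\end{proof}

Let $G$ be as in Theorem \ref{thm main} $(ii)$. It is not extendable, so $S=S(G)$ is complete by Lemma \ref{lem enlarge} $(a)$. Since $S$ is suitable and $\Gamma$-stable, $X_S$ descends to a birational model $Y$ of $X$. By \eqref{eq claim} we have $G\subset\Aut(Y)$, and the maximality of $G$ gives the result.

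\subsection*{Proof of Theorem \ref{thm main} $(iii)$}
All roots in $R$ are now inner and all rays have level $0$. Every $\Pi$-orbit in $N$ is either disjoint from $S$ or a union of blocks.

Assume that $G\subset G'$ with $\dim G'>\dim G$. The triangular structure of $R'=R(G')$ is $\Pi$-invariant. Take $(e,\rho)\in R'\setminus R$ and put $O=\Pi\rho$. The form $e$ is non-negative on $(S\cup O)\setminus\{\rho\}$. Suppose first that it vanishes on $O\setminus\{\rho\}$. If $\rho\in S$, we obtain (E2). If $\rho\notin S$, we obtain (E1) with $m=e$ and $v$ the sum of the elements of $O$.

Suppose now that $e$ is positive on some $\sigma\in O$. Since $\rho$ and $\sigma$ have the same level in $R'$, the root $e$ is inner in $R'$. The blocks of $R'$ therefore cut $O$ into parts that are not singletons, and the inner roots of $R'$ give the lifting required in (E3). If $O\subset S$, each block of $R$ in $O$ lies in one part. Moreover $\rho$ and $\sigma$ lie in different blocks of $R$, because $e\notin R$. So (E3) holds.

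Conversely, we produce in each case a $\Pi$-stable triangular set strictly containing $R$. Under (E1), the vector $v$ is not in $S$. It is orthogonal to $Q$, being fixed by the reflections $s_{\rho\sigma}$. We add the orbit of $(m,v)$ and make $\{v\}$ a block of level $1$. Under (E2), we raise the level of $\Pi\rho$ to $1$ and add the orbit of $(m,\rho)$. In both cases the added roots are outer, hence new.

Under (E3), the lifting gives an equivariant family $e'_{\rho\sigma}\in M$, for $\rho,\sigma$ in a common part, which satisfies (T1) on $S\cup O$. We add the roots $(e'_{\rho\sigma},\rho)$ with $\rho\neq\sigma$, take the parts as the blocks in $O$, and give every ray level $0$. It remains to check compatibility with the roots of $R$. The reflection $s_{\tau\tau'}\in W$ acts on $M$ by
\[x\longmapsto x+\pr{\tau-\tau'}x\,e_{\tau\tau'}.\]
If $O\subset S$ and $\rho\neq\sigma$ lie in a block of $R$ inside $O$, equivariance under $s_{\rho\sigma}$ reads $e'_{\rho\sigma}-2e_{\rho\sigma}=-e'_{\rho\sigma}$. Hence $e'_{\rho\sigma}=e_{\rho\sigma}$. If $O\cap S=\emptyset$, each $s_{\tau\tau'}$ fixes every $e'_{\rho\sigma}$. It then fixes $\rho$, which is the only element of $O$ where $e'_{\rho\sigma}$ is negative. Hence the roots of $R$ vanish on $O$. In both cases the new set is triangular.

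For the last assertion, an algebraic subgroup $G'\supset G$ of the same dimension has the same roots. By Lemma \ref{lem construct} and Proposition \ref{prop structure}, there is such a $G'\neq G$ exactly when $W$ lies in a larger finite subgroup of $\GL(N)$ that preserves $R$ and is normalized by $\Gamma$. This completes the proof of Theorem \ref{thm main}.

\medskip

In the next statement, a \emph{monomial summand} of $N$ is a non-zero direct summand, as a module over the group in question, on which the group acts by signed permutations of a basis. We write $\mathrm R_{L/k}$ for Weil restriction.

\begin{corollary}\label{cor tori}
\begin{enumerate}[$(a)$]
\item Let $W\subset\GL_n(\ZZ)$ be finite. Then $\GM^n\rtimes W$ is maximal in $\Bir(\PP^n_k)$ if and only if $W$ is a maximal finite subgroup and $\ZZ^n$ has no monomial summand.
\item Let $E$ be a torsor under a $k$-torus $T$. Then $T$ is maximal connected in $\Bir(E)$ if and only if $T$ is anisotropic and there are no finite separable field extensions $k\subset K\subsetneq L$ such that the projection $\mathrm R_{L/k}\GM\to\mathrm R_{L/k}\GM/\mathrm R_{K/k}\GM$ factors through $T$.
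\end{enumerate}
\end{corollary}

\begin{proof}
Here $S=\emptyset$. So (E2) never holds, and (E1) says that $N^\Pi\neq0$. In $(b)$, condition (E3) is the stated factorization, written in terms of character lattices: $O$ is the set of embeddings of $L$, partitioned by restriction to $K$. The existence of the lifting forces these embeddings to give distinct vectors of $N$.

In $(a)$, a maximal finite subgroup contains $-1$, so (E1) fails. In (E3) we have $O=-O$, and $e'_{\rho\sigma}$ takes the value $1$ on $-\rho$. Hence the parts are the pairs $\{\pm\rho\}$. The span of $O$ is then a monomial summand, with the common kernel of the $e'_{\rho,-\rho}$ as a complement. Conversely, the orbit of a basis vector of a monomial summand satisfies (E3).
\end{proof}

\section{Proofs of Theorems \ref{thm split} and \ref{thm fields}}\label{sec cont}

\begin{proof}[Proof of Theorem \ref{thm split}]
We first note that a triangular set has at most $2n$ rays. For each block $B$ with at least two elements, fix $\rho\in B$ and take the $|B|-1$ forms $e_{\rho\sigma}$ with $\sigma\neq\rho$. For each block with one element, take a root with that ray, which is necessarily outer. By \eqref{eq levels}, applied with the single ray in place of $c_j$ and starting from the highest level, these forms are linearly independent. There are at least $|S|/2$ of them.

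Let $G$ be connected and contain a split torus $T$ of dimension $n$. Then $\Gamma$ is trivial, and so is the torsor $E$. Among the connected algebraic subgroups containing $G$, choose one, $G'$, with as many rays as possible. By Lemma \ref{lem enlarge} $(b)$ and Lemma \ref{lem construct}, the set $S=S(G')$ is complete. By \eqref{eq claim} we get $G\subset\Aut^0(X_S)$. By Theorem \ref{thm main} $(i)$ and its proof, the groups $\Aut^0(X_S)$ are maximal connected, and two of them are conjugate if and only if their sets $S$ differ by a lattice isomorphism.

It remains to apply Gale duality, as in \cite{Ar,AS}. Given a complete set $S$, let $\mathcal A=(a_\rho)_{\rho\in S}$ be the classes of the basis vectors in $\ZZ^S/M$, and let $P$ be the monoid that they generate. Conversely, from a pair $(P,\mathcal A)$ we recover $M$ as the lattice of relations among the members of $\mathcal A$, and $S$ as the family of coordinate forms on $M$.

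Completeness says that there is no non-trivial relation with non-negative coefficients. Equivalently, the $a_\rho$ are non-zero and $P$ has no non-zero unit. In that case $P$ is generated by its irreducible elements, and they all occur in $\mathcal A$. Suitability says that each $a_\rho$ is a sum of members of $\mathcal A$ with indices other than $\rho$; it forces the coordinate forms to be distinct. This is automatic when $a_\rho$ is reducible. When $a_\rho$ is irreducible, it means that $a_\rho$ is repeated.
\end{proof}

For Theorem \ref{thm fields}, we take a reductive group that cannot be extended and add many translations along an affine space.

\begin{proposition}\label{prop unstable}
Let $G_0$ be an algebraic subgroup of maximal rank of $\Bir(X_0)$. Assume that $G_0$ is not extendable and that $S(G_0)$ is not complete. Then for each $r\geq1$ there is an algebraic subgroup $G$ of maximal rank of $\Bir(X_0\times\mathbb A^r)$, connected if $G_0$ is, such that every algebraic subgroup containing $G$ is extendable.
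\end{proposition}

\begin{proof}
We use a subscript $0$ for the objects attached to $G_0$. By Lemma \ref{lem enlarge}, the neutral component of $G_0$ is reductive. So (E1), (E2) and (E3) all fail for $G_0$. Put $T=T_0\times\GM^r$ and $N=N_0\oplus\ZZ^r$. Let $\rho_1,\ldots,\rho_r$ be the standard basis of $\ZZ^r$, with dual basis $\rho_i^*$.

Choose a finite $\Pi_0$-stable set $F\subset M_0$ that spans the cone $S_0^\vee$ and contains $0$, $a_0$ and $2a_0$ for some $a_0\neq0$. The set
\[R=R_0\cup\{(a-\rho_i^*,\rho_i)\mid a\in F,\ 1\leq i\leq r\}\]
is triangular, with the $\{\rho_i\}$ as blocks of level $1$. Its set of rays is $S=S_0\cup\{\rho_1,\ldots,\rho_r\}$. Let $G$ be the group attached to $R$ and $W_0$ by Lemma \ref{lem construct}. It is generated by $G_0$ and connected subgroups, so it is connected if $G_0$ is.

Let $G'\supset G$. We claim that $S(G')=S$. Suppose that $(e,v)\in R(G')$ with $v\notin S$. Write
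\[e=m+\sum_i u_i\rho_i^*,\qquad v=v_0-\sum_i t_i\rho_i,\]
with $m\in M_0$ and $v_0\in N_0$. A root of $G'$ is non-negative on all rays but its own. Hence $m\in S_0^\vee$, $u_i\geq0$ and $\pr{v_0}a+t_i\geq0$ for all $a\in F$ and all $i$. In particular $t_i\geq0$.

Assume that $u_i>0$ and $t_i>0$ for some $i$. Then $(e,v)$ is positive on $\rho_i$ and $(-\rho_i^*,\rho_i)$ is positive on $v$, so $v$ and $\rho_i$ have the same level in $R(G')$. By (T2), only one root with ray $\rho_i$ can be positive on $v$. Thus $\pr{v_0}a=-t_i$ for all non-zero $a\in F$, which cannot hold for both $a_0$ and $2a_0$. Hence $u_it_i=0$ for all $i$, and $\pr{v_0}m=-1$. If some $u_i$ were positive, then $t_i=0$, and $v_0$ would be non-negative on $F$ and hence on $m$. We conclude that every root of $G'$ with ray outside $S$ lies in $M_0$.

Put $O=\Pi_0v$. If $e$ vanishes on $O\setminus\{v\}$, then $e$ and the projection to $N_0$ of the sum of the elements of $O$ satisfy (E1) for $G_0$. Otherwise $e$ is inner, and the blocks of $G'$ cut $O$ into parts that are not singletons. The corresponding inner roots lie in $M_0$, and each is negative on exactly one element of $S_0\cup O$. So $O$ projects injectively onto an orbit in $N_0\setminus S_0$, which satisfies (E3) for $G_0$. Both cases are excluded, and the claim follows.

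The set $S$ is not complete. The root $(-\rho_1^*,\rho_1)$ is positive on no element of $S$, so it is an outer root of $G'$. By Proposition \ref{prop structure} $(c)$ and Lemma \ref{lem enlarge} $(a)$, the group $G'$ is extendable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm fields}]
Let $L/k$ be separable of degree $d\geq2$, and let $X_0=T_0=(\mathrm R_{L/k}\GM)^2$, a rational variety of dimension $2d$. The lattice $N_0$ has a basis $x_1,\ldots,x_d,y_1,\ldots,y_d$, on which $\Gamma$ acts by permuting the indices transitively. Put
\[z_i=(d+1)y_i-(y_1+\cdots+y_d).\]
The roots $(-x_i^*,x_i)$ and $(x_i^*,z_i-x_i)$ form a $\Gamma$-stable triangular set, with blocks $\{x_i,z_i-x_i\}$ and no outer root. Let $G_0$ be the connected group given by Lemma \ref{lem construct}. As in the proof of Proposition \ref{prop structure}, it is generated by $T_0$ and $d$ commuting images of $\mathrm{SL}_2$. So it is reductive and has exactly these roots. Its $2d$ rays are linearly independent, so $S_0$ is not complete. They form a single $\Pi_0$-orbit.

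We check that $G_0$ is not extendable. A $\Pi_0$-fixed vector $v$ is orthogonal to the $x_i^*$, so it is an integer multiple of $y=y_1+\cdots+y_d$. If $m$ is as in (E1), then $\pr ym=\pm1$ and $\pr{z_i}m\geq0$ for all $i$. Since $\sum z_i=y$, we get $\pr ym=1$. Then $\pr{y_i}m\geq1$ for all $i$, which contradicts $d\geq2$. So (E1) fails.

A form as in (E2), or as in (E3) with $O=S_0$, would take the value $-1$ or $-2$ on some $z_i-z_j=(d+1)(y_i-y_j)$. This is impossible because $d+1\geq3$. Finally, (E3) with $O\cap S_0=\emptyset$ requires a non-zero form vanishing on $S_0$, and there is none.

Proposition \ref{prop unstable} now gives the first assertion. Over a separably closed field all tori are split, so the second assertion follows from the first and Theorem \ref{thm split}.
\end{proof}

\begin{remark}
The bound $2d+1$ is not always optimal. If $k$ has a cyclic extension of degree $6$, let $\Gamma$ act on the hexagonal lattice by rotations of order dividing $6$. The resulting torus is rational, as are all tori of dimension $2$ \cite{Vo}. Since $-1\in\Gamma$ and there is no monomial summand, it is not extendable, by the proof of Corollary \ref{cor tori} $(a)$. So over number fields and finite fields, the first conclusion of Theorem \ref{thm fields} holds for all $n\geq3$.
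\end{remark}

\begin{remark}\label{rem low}
Let $k$ be algebraically closed. For $n=2$, the varieties $X_S$ are $\PP^1\times\PP^1$ and the planes $\PP(1,1,a)$. For $n=3$, they form the six series of \cite{AS}. Let us find the other maximal subgroups of maximal rank for $n\leq3$. By Theorem \ref{thm main}, they are reductive and $S$ is not complete. The sum $c_B$ of the rays of a block $B$ lies in the lattice $N'=Q^\perp$.

Suppose that some $c_B$ is non-zero. Then either there is a single block, or there are two, $N'\simeq\ZZ$, and the $c_B$ do not have opposite signs. Let $v$ be the primitive vector in the direction of $-\sum c_B$. Any $m$ with $\pr vm=-1$ can be moved into $S^\vee$ by an element of $Q$, so (E1) holds.

Hence all $c_B$ vanish and $N=\ZZ S\oplus N'$. As in Corollary \ref{cor tori}, the group $W$ must induce on $N'$ a maximal finite group with no monomial summand. Up to conjugacy, there is no such group in rank $1$. In rank $2$ there is the symmetry group $W_{\mathrm{hex}}$ of the hexagonal lattice. In rank $3$ there is $\mathfrak S_4\times\{\pm1\}$, acting on the root lattice or on the weight lattice of type $A_3$.

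For $n=2$ we obtain the automorphism group $\GM^2\rtimes W_{\mathrm{hex}}$ of the sextic del Pezzo surface, in agreement with \cite{Bl}. For $n=3$ we obtain exactly three further conjugacy classes: $\mathrm{PGL}_2\times(\GM^2\rtimes W_{\mathrm{hex}})$ and two groups $\GM^3\rtimes(\mathfrak S_4\times\{\pm1\})$.
\end{remark}

\begin{thebibliography}{00}

\bibitem{Ar}
I.~Arzhantsev, \textit{Gale duality and homogeneous toric varieties}, Comm.~Algebra 46, 2018, 3539--3552.

\bibitem{AS}
I.~Arzhantsev, K.~Shakhmatov, \textit{Automorphisms of toric varieties and Gale duality}, Preprint, 2026. arXiv:2609.09051.

\bibitem{Bl}
J.~Blanc, \textit{Sous-groupes alg\'ebriques du groupe de Cremona}, Transform.~Groups 14, 2009, 249--285.

\bibitem{BFT}
J.~Blanc, A.~Fanelli, R.~Terpereau, \textit{Connected algebraic groups acting on three-dimensional Mori fibrations}, Int.~Math.~Res.~Not., 2023.

\bibitem{Brion}
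M.~Brion, \textit{Some structure theorems for algebraic groups}, Proc.~Sympos.~Pure Math.~94, Amer.~Math.~Soc., 2017, 53--126.

\bibitem{CDK}
I.~Cheltsov, A.~Dubouloz, T.~Kishimoto, \textit{Toric $G$-solid Fano threefolds}, Selecta Math.~29, 2023.

\bibitem{CGP}
B.~Conrad, O.~Gabber, G.~Prasad, \textit{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem{Cox}
D.~A.~Cox, \textit{The homogeneous coordinate ring of a toric variety}, J.~Algebraic Geom.~4, 1995, 17--50.

\bibitem{De}
M.~Demazure, \textit{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann.~Sci.~\'Ecole Norm.~Sup.~(4) 3, 1970, 507--588.

\bibitem{FFZ}
A.~Fanelli, E.~Floris, S.~Zimmermann, \textit{Maximal subgroups in the Cremona group}, Preprint, 2023.

\bibitem{FZ}
P.~Fong, S.~Zikas, \textit{Connected algebraic subgroups of groups of birational transformations not contained in a maximal one}, C.~R.~Math.~361, 2023.

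\bibitem{Ko}
J.~Koll\'ar, \textit{Automorphisms of unstable $\PP^1$-bundles}, Preprint, 2024.

\bibitem{LL}
A.~Liendo, G.~Lucchini Arteche, \textit{Automorphisms of products of toric varieties}, arXiv preprint, 2021.

\bibitem{Nill}
B.~Nill, \textit{Complete toric varieties with reductive automorphism group}, Math.~Z.~252, 2006, 767--786.

\bibitem{SZ}
J.~Schneider, S.~Zimmermann, \textit{Algebraic subgroups of the plane Cremona group over a perfect field}, \'Epijournal G\'eom.~Alg\'ebrique 5, 2021.

\bibitem{Um}
H.~Umemura, \textit{On the maximal connected algebraic subgroups of the Cremona group I}, Nagoya Math.~J.~88, 1982, 213--246; \textit{II}, Adv.~Stud.~Pure Math.~6, 1985, 349--436.

\bibitem{Vo}
V.~E.~Voskresenski\u\i, \textit{Algebraic groups and their birational invariants}, Transl.~Math.~Monogr.~179, Amer.~Math.~Soc., 1998.

\end{thebibliography}
\end{document}
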